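\documentclass[11pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumitem,parskip,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\setlist[enumerate]{label=(\roman*),align=left,leftmargin=0pt}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}\newcommand{\F}{\mathbb{F}}\newcommand{\A}{\mathbb{A}}
\newcommand{\Af}{\mathbb{A}_{\mathrm{fin}}}\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cY}{\mathcal{Y}}\newcommand{\cV}{\mathcal{V}}\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Sym}{Sym}
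\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\reg}{reg}\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Vol}{Vol}\DeclareMathOperator{\CM}{CM}
\DeclareMathOperator{\sg}{sg}\DeclareMathOperator{\ch}{ch}
\newcommand{\Eis}{\mathrm{Eis}}\newcommand{\Fr}{\mathrm{Fr}}\newcommand{\Td}{T_q^{\mathrm{der}}}

\title{Derived Hecke action on the non-tempered first cohomology of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article determines the derived Hecke action on the first cohomology of a noncompact congruence hyperbolic manifold of odd dimension $n\geq5$. The eigensystems in this degree are neither tempered nor trivial: they are lifts of elliptic newforms $f$ of weight $(n+1)/2$. We show that on each eigenspace the Hodge star and the derived Hecke operators are multiples of one algebraic operator $H^1\to H^{n-1}_c$. The multipliers are the Beilinson regulator and the reductions modulo primes of a single motivic class, the Rankin--Eisenstein class of the adjoint of $f$. As a consequence, the strict derived Hecke algebra acts through a rational exterior algebra. It spans this algebra exactly when the $\ell$-adic realization of the class is nonzero, which we verify for forms with complex multiplication. The main ingredients are an identity in the $K$-theory of number fields between geodesic cycles and CM points, and a Lefschetz formula for extension classes.
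\end{abstract}

\section{Introduction}
\label{s1}
The derived Hecke algebra of Venkatesh \cite{V} enlarges the Hecke action on the cohomology of an arithmetic manifold by operators that raise the degree. For a tempered cuspidal eigensystem, he conjectures that these operators are governed by the reductions modulo primes of classes in the motivic cohomology of the adjoint motive. Prasanna and Venkatesh \cite{PV} conjecture that the archimedean regulators of the same classes govern a similar action on harmonic forms. Derived Hecke operators have been matched with motivic classes for tori \cite{V}, for dihedral forms of weight one \cite{HV}, \cite{DHRV}, \cite{Zh}, and for the trivial eigensystem of a division algebra. The last case is due to Venkatesh over imaginary quadratic fields and to Sahu \cite{Sahu} over all number fields. It suggests that the theory extends past the tempered spectrum, with higher Tate twists and operators of higher degree. In all these cases the motive is of Artin--Tate type. We prove both the $\ell$-adic and the archimedean statement for a family of eigensystems that are neither tempered nor trivial, and whose motives are symmetric squares of modular forms.

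Let $j\geq2$ and $n=2j+1$. Let $V$ be a quadratic space over $\Q$ of signature $(n,1)$ with discriminant character $\chi$, and let $Y$ be the arithmetic manifold of $\SO(V)$ at a neat level. Up to commensurability, the components of such manifolds are all the noncompact arithmetic hyperbolic $n$-manifolds. By the work of Kudla--Millson \cite{KM} and Bergeron--Li--Millson--Moeglin \cite{BLMM} there is a decomposition into Hecke eigenspaces
\begin{equation}
\label{1.1}
H^1(Y,\Qb)=\bigoplus_{f,\eta}H^1(Y,\Qb)_{f,\eta},
\end{equation}
where $f$ runs over the newforms of weight $j+1$ up to twist and $\eta$ over quadratic characters (Section~\ref{s3.2}). The Arthur parameter of a summand is $\eta\otimes\big((\Ad f\otimes\chi)\boxplus[2j-1]\big)$.

There are two ways to pass from degree $1$ to degree $n-1$. Every class in $H^1(Y,\CC)$ has a square-integrable harmonic representative. So there is a Hodge star $*\colon H^1(Y,\CC)\to H^{n-1}_c(Y,\CC)$, for which $\int_Y\alpha\cup*\beta$ is the bilinear $L^2$ pairing. On the other hand, let $q$ be a good prime and $Y_0(q)$ the covering of $Y$ defined by an isotropic line $I$ modulo $q$. The finite group $\SO(I^\perp/I)$ has an \'etale Euler class $e_q$ of degree $n-2$ with coefficients in the cyclic group
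\[\Delta_q=H^1\big(\F_{q^2},\Z_\ell(j)\big)\cong K_{2j-1}(\F_{q^2})\otimes\Z_\ell .\]
It plays the role that the Shimura class has in dimension $3$. Inserting it in the Hecke correspondence $Y_0(q)$ gives a derived Hecke operator (Section~\ref{s3.1})
\[\Td\colon H^1(Y,\Z_\ell)\to H^{n-1}_c(Y,\Delta_q).\]

The motivic class that controls these operators is the Rankin--Eisenstein class $\kappa_f$ of $\Ad f\otimes\chi(j)$ (Section~\ref{s2.4}). It comes from the motivic cohomology of the square of a Kuga--Sato variety and is unique up to $\Qb^\times$. It has a Beilinson regulator $\reg_\infty(\kappa_f)\in\CC$ and $\lambda$-adic realizations $\kappa_{f,\lambda}\in H^1(\Q,\Ad f\otimes\chi(j))$. As in the reciprocity law of \cite{V}, we define its reduction at $q$ by restricting to $\F_{q^2}$ and pairing with Frobenius:
\[\reg_q(\kappa_f)=\tr\big(\kappa_{f,\lambda}|_{\F_{q^2}}\circ\Fr_q^2/\det\Fr_q\big)\in\Delta_q\otimes\cO_\lambda .\]

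\begin{theorem}
\label{t1.1}
Suppose that $H^1(Y,\Qb)_{f,\eta}\neq0$. There are a number field $E$, a finite set of primes $S$ and an injective $E$-linear map
\[\star_f\colon H^1(Y,E)_{f,\eta}\to H^{n-1}_c(Y,E)\]
with the following properties.
\begin{enumerate}
\item The Hodge star on $H^1(Y,\CC)_{f,\eta}$ equals $c_n\reg_\infty(\kappa_f)\,\star_f$, where $c_n\neq0$ depends only on $n$.
\item For distinct primes $\ell,q\notin S$ and each place $\lambda\mid\ell$ of $E$,
\[\Td=\eta(q)\reg_q(\kappa_f)\,\star_f\quad\text{on }H^1(Y,\cO_\lambda)_{f,\eta}.\]
\end{enumerate}
\end{theorem}

The theorem has no hypothesis on $f$, on its Galois representation, or on the residue of $q$ modulo $\ell$. It leads to a structure theorem of the kind proved in \cite{V} and \cite{Sahu} for the trivial eigensystem. Our classes need not be cuspidal. We therefore let the strict derived Hecke algebra $\mathbb{T}'_\ell$ act on the intersection cohomology $IH^*(Y)$, which is $H^1(Y)$ in degree $1$ and $H^{n-1}_c(Y)$ in degree $n-1$. Set
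\[\mathcal{H}=H^1(Y,E)_{f,\eta}\oplus\star_fH^1(Y,E)_{f,\eta}\subseteq IH^*(Y,E),\]
and extend $\star_f$ by zero on the second summand.

\begin{theorem}
\label{t1.2}
After enlarging $S$, the following holds for each $\ell\notin S$ and $\lambda\mid\ell$.
\begin{enumerate}
\item The algebra $\mathbb{T}'_\ell$ preserves $\mathcal{H}\otimes E_\lambda$ and acts on it through $\cO_\lambda[\star_f]$.
\item If $\kappa_{f,\lambda}\neq0$, then the image of $\mathbb{T}'_\ell$ spans $E[\star_f]\otimes E_\lambda$, and $\mathcal{H}\otimes E_\lambda$ is a free module over this algebra, generated in degree one. If $\kappa_{f,\lambda}=0$, then $\mathbb{T}'_\ell$ acts by scalars.
\item If $f$ has complex multiplication, then $\kappa_{f,\lambda}\neq0$.
\end{enumerate}
\end{theorem}

By Theorem~\ref{t1.1}(ii), the indexing of derived Hecke operators by linear forms on Galois cohomology identifies $E[\star_f]$ with $\bigwedge^*(E\kappa_f)^\vee$. Thus the motivic rational structure preserves the cohomology with algebraic coefficients. This is the analogue of Venkatesh's conjecture for these eigensystems. We do not prove that $\kappa_{f,\lambda}\neq0$ for forms without complex multiplication. Since $\reg_\infty(\kappa_f)\ne0$, this would follow from the injectivity of the $\ell$-adic regulator, a standard conjecture that \cite{V} assumes in formulating the tempered case. Our method needs modular curves and absolutely convergent Eisenstein series, so it covers neither other totally real fields nor $n=3$.

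The key step is a comparison of two trace formulas with values in $K$-theory. The space $H^1(Y)$ is spanned by totally geodesic hypersurfaces. A matrix coefficient of $\Td$ between two of them is a sum of integrals of $e_q$ over hyperbolic manifolds of dimension $2j-1$. Each integral concerns only the \emph{trivial} eigensystem of a smaller orthogonal group. In the spirit of \cite{V} and \cite{Sahu}, it is the reduction of an element of $K_{2j-1}(\Qb)$, namely Goncharov's volume class \cite{Gon}. On the other side, a Lefschetz formula writes $\reg_q(\kappa_f)$ as a sum over elliptic curves in characteristic $q$. The supersingular terms cancel, and the ordinary terms are reductions of Eisenstein symbols at CM points. We show that the two sums agree term by term already in $K_{2j-1}(\Qb)\otimes\Q$ (Proposition~\ref{p4.1}). By Borel's theorem this is an identity between real numbers, and it follows from Siegel's mass formula. The archimedean computations behind the comparison go back to the two treatments of the symmetric square $L$-function by Shimura \cite{Shimura} and Zagier \cite{Zag}.

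The proofs of both theorems are completed in Section~\ref{s6}. An appendix contains the Lefschetz formula.

\subsection{Notation and conventions}
\label{s1.1}
Put $k=j-1$. We write $A\doteq B$ if $A=cB$ for a nonzero constant $c$ that depends only on $j$. Unspecified signs $\pm$ in displayed formulas also depend only on $j$. A quadratic character $\xi$ may be trivial, and $F_\xi$ is the field that it cuts out. We take $\Qb\subset\CC$ and always assume $\ell>4^j$. For an odd prime $q\neq\ell$ we fix a place $\mathfrak{q}$ of $\Qb$ above $q$ and put $\F=\F_{q^2}$. The symbol $\Fr_q$ denotes geometric Frobenius.

Write $Q(y)=\langle y,y\rangle$ for the form on $V$. Then $F_\chi=\Q\big(\sqrt{(-1)^{j+1}\det V}\big)$ and $\chi(-1)=(-1)^j$. Let $\mathsf{G}=\SO(V)$, let $\mathsf{X}=\{z\in V_\R\mid Q(z)=-1\}$, and set
\[Y=\mathsf{G}(\Q)\backslash\mathsf{X}\times\mathsf{G}(\Af)/\mathsf{K},\qquad\mathsf{K}=\textstyle\prod_pK_p\text{ neat}.\]
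We fix an orientation of $V_\R$, which orients $Y$. The cusps of $Y$ are tori with unipotent monodromy. An odd prime $p$ is \emph{good} if $K_p$ is the stabilizer of a self-dual lattice $L_p$. A quadratic character $\eta$, composed with the spinor norm, is a locally constant function on $Y$ when $\mathsf{K}$ is small enough.

\section{Classes in $K$-theory and motivic cohomology}
\label{s2}
This section constructs the classes that enter the two trace formulas.

\subsection{Regulators}
\label{s2.1}
A representation of a group $\Gamma$ on a projective module over a $\Z[1/\ell]$-algebra $R$ has an \'etale Chern character $\ch_j\in H^{2j}(\operatorname{Spec}R\times B\Gamma,\Z_\ell(j))$. Slant product with it is a map $H_{2j-1}(\Gamma,\Z_{(\ell)})\to H^1(R,\Z_\ell(j))$. For a number field $F$ and $\Gamma=\GL_\infty(F)$ this map kills decomposable elements, because $\ch_j$ is additive. Rationally it therefore factors through the space of indecomposables $K_{2j-1}(F)_\Q=H^1_{\mathcal M}(F,\Q(j))$, where it is the $\ell$-adic regulator $r_\ell$. The Borel class gives the real regulator $r_\infty$ in the same way, and $r_\infty\doteq$ Beilinson's regulator \cite{BG}. Let $\mathcal{K}(\xi)$ be the eigenspace of a quadratic character $\xi$ in $K_{2j-1}(\Qb)_\Q$.

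\begin{theorem}[Borel \cite{Borel}, Soul\'e \cite{Soule}]
\label{t2.1}
If $\xi(-1)=(-1)^j$, then $\mathcal{K}(\xi)=0$. Otherwise $\mathcal{K}(\xi)$ is a $\Q$-line on which $r_\infty$ and $r_\ell$ are injective.
\end{theorem}

Let $F$ be a compositum of at most two quadratic fields and $R$ its local ring at $\mathfrak q$. Since $\ell-1>4j$, we have $H^0(F,\Q_\ell/\Z_\ell(j))=0$. Hence $H^1(R,\Z_\ell(j))$ embeds in $H^1(F,\Q_\ell(j))$. If $r_\ell(\gamma)$ lies in this subgroup, then $\red(\gamma)\in\Delta_q$ denotes its restriction to $\F$.

\subsection{Congruence classes and the Euler class}
\label{s2.2}
Let $M$ be a hyperbolic manifold of finite volume and $M^*$ its compactification by one point at each cusp. Then $H^d(M^*)=H^d_c(M)$ for $d\geq2$. Let $\widetilde M\to M$ be a Galois covering with finite group $\mathcal{G}$ in which the cusp groups map to $q$-groups. This holds for congruence coverings at $q$ when the cusps are unipotent. For a finite abelian $\ell$-group $\Lambda$ we obtain a congruence class map
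\begin{equation}
\label{2.1}
H^*(\mathcal{G},\Lambda)\to H^*_{\mathcal{G}}(\widetilde M^*,\Lambda)=H^*(M^*,\Lambda).
\end{equation}
It is compatible with pullback, change of group and transfer. In degrees $\geq2$ it is obtained by lifting a class, uniquely, to the cohomology of $\mathcal{G}$ relative to the images of the cusp groups. We use the same letter for a class and its image.

Let $W$ be a nondegenerate quadratic module of rank $2r$. An \emph{orientation} is an element $o\in\det W$ with $\langle o,o\rangle=(-1)^r$. Its star operator $*_o$ is an involution of $\bigwedge^rW$ with eigenspaces $\bigwedge_+$ and $\bigwedge_-$. The virtual representation $[W]=\bigwedge_+-\bigwedge_-$ of $\SO(W)$ changes sign with $o$, and its character is $\prod_i(t_i-t_i^{-1})$ up to sign. For $W$ of rank $2j$ over $\F_q$, oriented over $\F$, put
\[e(W)=\ch_j[W]\in H^{2j}\big(\operatorname{Spec}\F\times B\SO(W),\Z_\ell(j)\big)=H^{2j-1}\big(\SO(W),\Delta_q\big).\]
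This is $2^j$ times the Euler class. \emph{It vanishes on the stabilizer of an anisotropic vector}, since the reflection in that vector intertwines $\bigwedge_+$ and $\bigwedge_-$.

An oriented real space of signature $(2r-1,1)$ has the orientation $i^{r-1}e_0\wedge\dots\wedge e_{2r-1}$, where $(e_i)$ is a positive orthonormal basis. If the space is rational with discriminant character $\xi$, this orientation is defined over $F_\xi$, and Galois acts on it by $\xi$. It can be reduced modulo $\mathfrak q$ on a self-dual lattice. An isotropic line in a hyperbolic plane orients the plane by $u\wedge u'$, where $u$ spans the line, $u'$ is isotropic and $\langle u,u'\rangle=1$. Hence for a good prime $q$ and an isotropic line $I\subset L_q/qL_q$, the space $I^\perp/I$ is oriented. We set $e_q=e(I^\perp/I)$.

\subsection{The class of a hyperbolic manifold}
\label{s2.3}
The first part of the next result is Goncharov's theorem \cite{Gon}; see also \cite{Kue}. We repeat the construction in a form that can be reduced modulo $\mathfrak q$.

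\begin{proposition}
\label{p2.2}
Let $W$ be an oriented rational quadratic space of signature $(2j-1,1)$ with discriminant character $\xi$. Let $M$ be the quotient of one sheet of its hyperboloid by a neat arithmetic group $\Gamma\subset\SO(W)$. There is a class $[M]\in\mathcal{K}(\xi)$ with $r_\infty[M]\doteq\vol(M)$. If $\Gamma$ preserves a self-dual $\Z_{(q)}$-lattice with reduction $\overline W$, then
\[\red[M]=\pm\int_{M^*}e(\overline W).\]
\end{proposition}

\begin{proof}
Let $\Gamma_q\subset\SO(W)(\Q)$ be the stabilizer of the lattice and the sheet. Each cusp group of $\Gamma$ lies in a unipotent subgroup $N_i\cong\Z_{(q)}^{2j-2}$ of $\Gamma_q$. Let $P_i=\Z\ltimes N_i\subset\Gamma_q$, where the generator of $\Z$ acts by $2$ and $1/2$ on a hyperbolic pair adapted to the cusp. It acts on $H_d(N_i)=\bigwedge^dN_i$ by $2^d$. Since $\ell>4^j$, we get $H_d(P_i,\Z_{(\ell)})=0$ for $d\geq2$. The relative fundamental class of $M$ therefore defines an element
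\[z\in H_{2j-1}(\Gamma_q,\{P_i\};\Z_{(\ell)})=H_{2j-1}(\Gamma_q,\Z_{(\ell)}).\]
Let $[M]$ be the image of $z$ in $K_{2j-1}(F_\xi)_\Q$ under the virtual representation $[W]$. It lies in $\mathcal{K}(\xi)$. As $[W]$ is defined over the local ring at $\mathfrak q$, the element $\red[M]$ is the value of $e(\overline W)$ on $z$. The groups $N_i$ are uniquely $\ell$-divisible, so $e(\overline W)$ has only one lift to $H^{2j-1}(\Gamma_q,\{N_i\};\Delta_q)$. Hence its lift relative to the $P_i$ and its lift \eqref{2.1} agree on $M^*$. This gives the formula for $\red[M]$.

The Borel class is represented, up to a constant, by the invariant form $\sum_\tau\operatorname{sgn}(\tau)\tr(X_{\tau(1)}\cdots X_{\tau(2j-1)})$ on Hermitian matrices \cite{BG}. Let $e_0$ be the negative basis vector of $W_\R$. Let $X_i\in\mathfrak{so}(W_\R)$ exchange $e_0$ with $e_i$ and kill the other basis vectors. A transposition of two positive basis vectors changes the sign of $*_o$. So the pullback of the form by $[W]$ takes the value $(2j-1)!\,\tr(*_oX_1\cdots X_{2j-1}\mid\bigwedge^jW)$ on the $X_i$. The product $X_1\cdots X_{2j-1}$ kills all basis monomials except $e_0\wedge e_2\wedge\cdots$ and $e_1\wedge e_3\wedge\cdots$, and it exchanges these two up to sign. It commutes with $*_o$, which also exchanges their lines. The trace thus has absolute value $2$, and the pullback is $\doteq$ the volume form.

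In upper half-space coordinates $(u,r)$ at a cusp, the volume form has a $P_i$-invariant primitive proportional to $r^{2-2j}du_1\cdots du_{2j-2}$. Its value on $z$ is therefore the volume of a truncation of $M$ plus boundary terms equal to the volumes of the cusps. This proves $r_\infty[M]\doteq\vol(M)$. By Theorem~\ref{t2.1}, $[M]$ does not depend on $q$.
\end{proof}

\subsection{Rankin--Eisenstein classes}
\label{s2.4}
Let $N\geq3$ be a multiple of the conductor of $\chi$ and $\mathsf{K}(N)\subset\GL_2(\widehat\Z)$ the principal congruence subgroup. Let $\cY$ be the modular curve over $\Q$ of elliptic curves $A$ with a $\mathsf{K}(N)$-class of trivializations $\iota$ of the Tate module. Thus $\cY(\CC)=\GL_2(\Q)\backslash\GL_2(\A)/\CC^\times\mathsf{K}(N)$. Let $\mathcal{A}$ be the universal curve and $\cV=\Sym^kH^1(\mathcal{A}/\cY)$. The largest irreducible summand of $\End\cV$ is $\Sym^{2k}H^1(\mathcal{A}/\cY)(k)$. Beilinson's Eisenstein symbols \cite{Bei} in $H^{2k+1}_{\mathcal M}(\mathcal{A}^{2k},\Q(2k+1))$ thus give classes in $H^1(\cY,\End\cV(j))$ with values in this summand.

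The Hodge realization of a symbol is a real analytic section of $\End\cV$. Its component of type $(0,0)$ is $\doteq\sum_{\gamma\neq0}\upsilon(\iota^{-1}\gamma)(\operatorname{area}(A)/|\gamma|^2)^j$, summed over the periods $\gamma$ of $A$. Here $\upsilon$ is the Fourier transform of the rational divisor of degree zero on $(\Z/N)^2$ that defines the symbol; see \cite{Den} and \cite[\S3]{BC}. We take for $\upsilon$ the indicator function of $(\Z/N)^\times\cdot(1,0)$, whose inverse Fourier transform is rational. We multiply the symbol by $\chi\circ\det$ and by a suitable rational number. The result is a motivic class $\Eis$ on $\cY_{F_\chi}$, in the $\chi$-eigenspace for Galois, whose $(0,0)$-component is $\doteq$
\[\mathcal{E}(g)=\sum_{\gamma\in\mathsf{B}(\Q)\backslash\GL_2(\Q)}\mathfrak{f}(\gamma g),\qquad\mathfrak{f}\begin{pmatrix}y&x\\0&1\end{pmatrix}=\chi(y)|y|^j.\]
Here $\mathsf{B}$ is the upper triangular subgroup. The function $\mathfrak f$ is invariant under the centre and $\CC^\times\mathsf{K}(N)$, and is supported on $\mathsf{B}(\A)\CC^\times\mathsf{K}(N)$. A multiple of $\Eis$ spreads out integrally. So for $\ell$ and $q$ outside a finite set its $\ell$-adic realization is integral and specializes to $\cY_\F$.

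The compactly supported cohomology of $\cV$ is concentrated in $\mathbb{M}=H^1_c(\cY_{\Qb},\cV)$, also modulo $\ell\nmid N$. Cup product with $\Eis$ gives an extension class $\kappa\in\operatorname{Ext}^1(\mathbb{M},\mathbb{M}(j))$ in every realization. Under the Hecke algebra,
\begin{equation}
\label{2.2}
\mathbb{M}\otimes\Qb=\mathbb{M}_{\mathrm{Eis}}\oplus\bigoplus_\pi\pi^{\mathsf{K}(N)}\otimes M_\pi ,
\end{equation}
where $\pi$ runs over the finite parts of cuspidal representations of weight $j+1$ and $M_\pi$ has rank two. For $v\in\pi$ and $v^\vee\in\pi^\vee$, the matrix coefficient $v^\vee\kappa v$ is a class for $\End(M_\pi)\otimes\chi(j)$. These are the Rankin--Eisenstein classes. They are the projections to $M_\pi\otimes M_\pi^\vee$ of the pushforward of $\Eis$ to $H^{2j+1}_{\mathcal M}(\mathcal{A}^k\times\mathcal{A}^k,\Q(2j))$ \cite{KLZ}, \cite{BC}. We identify such a class with the collection of its Hodge and $\lambda$-adic realizations.

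An extension of a real Hodge structure of type $\{(j,0),(0,j)\}$ by its $j$-th twist is classified by an endomorphism of type $(0,0)$. For $M_\pi$, we let $\reg_\infty$ be the eigenvalue of this endomorphism on the $(j,0)$-line. We use the regulator integral of \cite[\S6]{KLZ} and \cite[\S6]{BC} in the following form. On holomorphic cusp forms the endomorphism attached to $\kappa$ is $\doteq\mathcal{R}$, where $\mathcal{R}$ is multiplication by $\mathcal{E}$ followed by orthogonal projection to the cusp forms.

\begin{lemma}
\label{l2.3}
Let $f$ be a newform of weight $j+1$. As $N$, $v$, $v^\vee$ and the twist $\pi$ of $f$ vary, the classes $v^\vee\kappa v$ are $\Qb$-multiples of a single one, $\kappa_f$. It has trace zero. If $f$ has complex multiplication by $F_\xi$ and $\reg_\infty(\kappa_f)\neq0$, then $\kappa_{f,\lambda}$ has nonzero projection to the summand $\xi$ of $\Ad f$.
\end{lemma}

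\begin{proof}
In the limit over $N$, the Eisenstein symbols with trivial nebentypus form a principal series representation of $\GL_2(\Af)$ (Beilinson; see \cite[\S7]{LSZ}). It is irreducible because $j\geq2$. The expression $v^\vee\kappa v$ is an invariant trilinear function of $\Eis$, $v$ and $v^\vee$. Three irreducible representations of $\GL_2(\Q_p)$ admit at most one invariant trilinear form up to a scalar \cite{Prasad}. So the values for a fixed $\pi$ lie on a line. Cup product with a character of the determinant commutes with $\kappa$ and identifies the objects $\End M_\pi$ for the twists of $f$. This identification respects $\reg_\infty$ and $\Fr_q^2/\det\Fr_q$. The first assertion follows.

The class $\kappa$ and the Hecke operators come from morphisms in Voevodsky's rigid category of geometric motives, acting on the summand of the compactly supported motive of $\mathcal{A}^k$ that realizes to $\mathbb{M}$. Choose a Hecke operator that acts on \eqref{2.2} as $v\otimes v^\vee$. The categorical trace of its composite with $\kappa$ lies in $\mathcal{K}(\chi)\otimes\Qb=0$. Realizations are tensor functors \cite{Huber}, so $\tr\kappa_f=0$.

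In the CM case, multiplication by $\xi\circ\det$ acts on $\pi\otimes M_\pi$ as an automorphism of $\pi$ tensored with a generator $J$ of $\xi\subset\Ad f$. Inserting this operator in the trace gives an element of $\mathcal{K}(\xi\chi)\otimes\Qb$ whose realizations are $\tr(\kappa_fJ)$. Its real regulator is a nonzero multiple of $\reg_\infty(\kappa_f)$. Now apply Theorem~\ref{t2.1}.
\end{proof}

For $a\geq1$ define $\reg_{q,a}(\kappa_f)$ like $\reg_q(\kappa_f)$, using $(\Fr_q^2/\det\Fr_q)^a$. Let $\langle q\rangle$ be pullback by $(A,\iota)\mapsto(A,q\iota)$, and put $\Psi_q=\Fr_q^2\langle q\rangle^{-1}$ on $\mathbb{M}$.

\begin{corollary}
\label{c2.4}
Let $h$ be a Hecke operator with algebraic coefficients that kills all summands of \eqref{2.2} except those where $\pi$ is a twist of $f$. There is a number $B(h)\in\Qb$ such that, for all $a\geq1$ and all $\ell\neq q$ outside a finite set,
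\[\tr(h\mathcal{R})\doteq B(h)\reg_\infty(\kappa_f),\qquad\chi(q)^a\tr(\kappa|_\F\circ h\Psi_q^a)=B(h)\reg_{q,a}(\kappa_f).\]
\end{corollary}

\begin{proof}
By Lemma~\ref{l2.3}, the partial trace of $\kappa h$ over the factors $\pi^{\mathsf{K}(N)}$ has the form $B(h)\kappa_f$. For large $\ell$ this holds over $\cO_\lambda$. Indeed, \eqref{2.2} is then integral and the residual representation of $f$ is absolutely irreducible \cite{Ribet}. Comparing determinants shows that $\End(M_\pi)(j)$ has no residual invariants over $F_\chi$, so its $H^1$ is torsion-free. The Eichler--Shimura relation gives $\Psi_q=q^j\Fr_q^2/\det\Fr_q$ on $M_\pi$. Finally, the generator of $\operatorname{Gal}(\F/\F_q)$ acts on $\Delta_q$ by $q^j$ and on $\reg_{q,a}(\kappa_f)$ by $\chi(q)$. So the factor $\chi(q)q^j$ acts trivially.
\end{proof}

\section{Hecke algebra and special cycles}
\label{s3}
\subsection{Derived Hecke algebra}
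\label{s3.1}
Let $IH^*(Y,\Lambda)$ be the cohomology of $Y^*$ with coefficients in $\tau_{\leq j}Ri_*\Lambda$, where $i\colon Y\hookrightarrow Y^*$. It is a module over $H^*(Y^*)$. It equals $H^d(Y,\Lambda)$ for $d\leq j$ and $H^d_c(Y,\Lambda)$ for $d\geq j+2$. We take $\ell$ so large that these groups are torsion-free over $\Z_\ell$ and commute with reduction modulo $\ell^r$.

Let $q$ be good and $g\in\mathsf{G}(\Q_q)$. The group $K_{q,g}=K_q\cap gK_qg^{-1}$ defines a manifold with two covering maps $\pi,\widetilde\pi$ to $Y$. A class $\alpha\in H^*(K_{q,g},\Lambda)$ gives, through \eqref{2.1}, the derived Hecke operator
\[h_{g,\alpha}(\beta)=\pi_!(\widetilde\pi^*\beta\cup\alpha)\]
on $IH^*$. Operators at different primes commute up to the usual sign. As in \cite{V} and \cite{Sahu}, the strict algebra $\mathbb{T}'_\ell$ is generated by the ordinary Hecke operators at good primes and by the limits $\varprojlim t_r$. Here $t_r$ lies in the algebra generated by the $h_{g,\alpha}$ with $\Lambda=\Z/\ell^r$ and $q\equiv1\pmod{\ell^r}$.

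If $g$ acts by $q^{-1}$ and $q$ on a hyperbolic pair of $L_q$ and trivially on its complement, then $K_{q,g}$ is the stabilizer of an isotropic line $I\subset L_q/qL_q$. The lattice $gL_q$ is the neighbour of $L_q$ along $I$. For this $g$ we put $T_q=h_{g,1}$ and $\Td=h_{g,e_q}$.

\begin{lemma}
\label{l3.1}
Fix a good prime $p$. For $0<d<n-1$, the eigenvalues of $T_p$ on $H^d(Y,\CC)$ have absolute value less than $\deg T_p$. Consequently, for large $\ell$ and all good $q\neq p,\ell$, the map $H^d(K_q,\Z/\ell^r)\to H^d(Y^*,\Z/\ell^r)$ is zero for $0<d<n$.
\end{lemma}

\begin{proof}
The interior cohomology is a subquotient of the space of $L^2$ harmonic forms, on which $T_p$ is a sum of $\deg T_p$ isometries. An eigenform whose eigenvalue has absolute value $\deg T_p$ is fixed by a noncompact open subgroup of $\mathsf{G}(\Q_p)$, hence by $\mathrm{Spin}(V)(\Q_p)$. By strong approximation it is an invariant form on each sheet of $\mathsf{X}$, so it is zero.

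The boundary cohomology is the sum over the cusps of the constant $d$-forms on tori. Normalize the metric of each torus by the primitive vector on its isotropic line, and use the supremum norm. In passing to a neighbour this vector is multiplied by $p^{-1}$ once and by $p$ in $p^{2j}$ cases. In the remaining $m_0$ cases it is unchanged. The norm of $T_p$ is thus at most $p^d+p^{2j-d}+m_0<1+p^{2j}+m_0$.

A congruence class at $q$ has equal pullbacks under the two maps defining $T_p$, so $T_p$ multiplies it by $\deg T_p$. By duality $T_p-\deg T_p$ is invertible on $H^d_c(Y,\Z_\ell)$ for $2\leq d<n$ and large $\ell$. Finally, $H^1(K_q,\Z/\ell^r)=0$.
\end{proof}

\subsection{Special cycles}
\label{s3.2}
Let $\phi$ be a $\mathsf{K}$-invariant rational Schwartz function on $V(\Af)$ and $m\in\Q_{>0}$. The special cycle $Z(m,\phi)$ is the properly immersed hypersurface
\[\mathsf{G}(\Q)\backslash\{(y,z,g)\in V\times\mathsf{X}\times\mathsf{G}(\Af)\mid Q(y)=m,\ z\perp y\}/\mathsf{K},\]
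cooriented by $y$ and weighted by $\phi(g^{-1}y)$. We use three known facts.

\begin{enumerate}
\item The series $\Theta(\phi)=\sum_mZ(m,\phi)e^{2\pi im\tau}$ is a cusp form of weight $j+1$ on a congruence subgroup, with values in $H^1(Y)$. It is $\doteq$ the class of the theta series $\theta(\phi)$ formed with the closed $1$-form $e^{-2\pi(Q(y)+2\langle y,z\rangle^2)}d\langle y,z\rangle$ \cite{KM}.
\item In the limit over $\mathsf{K}$, the restrictions of the $Z(m,\phi)$ to connected components span $H^1(Y,\Q)$. Equivalently, the classes $\eta Z(m,\phi)$ span. Every class has an $L^2$ harmonic representative \cite{BLMM}.
\item The theta lift to $\SO(V)$ of a constituent of $f|_{\SL_2}$ has the Satake parameters of $(\Ad f\otimes\chi)\boxplus[2j-1]$ wherever it is unramified \cite{Rallis}, \cite{Kudla}.
\end{enumerate}

The cusp forms of weight $j+1$ on congruence subgroups decompose according to the twist classes of newforms. The $f$-component consists of the forms whose coefficients satisfy
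\begin{equation}
\label{3.1}
a_{pm}+p^ja_{m/p}=a_p(f)a_m
\end{equation}
for all primes $p\equiv1$ modulo a sufficiently divisible integer. Let $Z(m,\phi)_f$ be the coefficients of the $f$-component of $\Theta(\phi)$. We define $H^1(Y,\Qb)_{f,\eta}$ as the $\mathsf{K}$-invariants in the span of the classes $\eta Z(m,\phi)_f$ of all levels. Facts (ii) and (iii) give the decomposition \eqref{1.1} into distinct Hecke eigenspaces.

\subsection{Derived special cycles}
\label{s3.3}
Let $q$ be good. Suppose that $\phi=1_{L_q}\otimes\phi^q$ is $\ell$-integral and that $m$ is a $q$-adic unit. The $K_q$-orbits of vectors of norm $m$ in $V(\Q_q)$ are
\[O_a=\{y\mid Q(y)=m,\ q^ay\text{ is primitive in }L_q\},\qquad a\geq0.\]
For $a\geq1$ the vector $q^ay$ spans an isotropic line modulo $q$. So $e_q$ defines a compactly supported class on the hypersurface $Z(m,1_{O_a}\otimes\phi^q)$. We denote its pushforward by $Z_{q,a}(m,\phi)\in H^{n-1}_c(Y,\Delta_q)$.

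\begin{proposition}
\label{p3.2}
\begin{enumerate}
\item We have $\Td Z(m,\phi)=\pm Z_{q,1}(m,\phi)$, with a sign depending only on $j$.
\item Let $\ell$ be large, let $q\equiv1\pmod{\ell^r}$, and let $h=h_{g,\alpha}$ have degree $d$ and coefficients $\Z/\ell^r$. If $0<d<n-2$, then $hZ(m,\phi)=0$. If $d=n-2$, then
\[hZ(m,\phi)=\sum_{a\geq1}\gamma_a\big(Z_{q,a}(m,\phi)\big)\]
for homomorphisms $\gamma_a\colon\Delta_q\to\Z/\ell^r$, almost all zero, that depend only on $h$.
\end{enumerate}
\end{proposition}

\begin{proof}
The cycle $\widetilde\pi^*Z(m,\phi)$ splits according to the $K_{q,g}$-orbits of vectors $y\in gL_q$ of norm $m$. On each piece $\alpha$ restricts to the stabilizer of $y$ in $K_{q,g}$, and $\pi_!$ corestricts it to the stabilizer $K_y$ of $y$ in $K_q$. Hence $h_{g,\alpha}Z(m,\phi)$ is the sum over $a$ of the pushforwards from $Z(m,1_{O_a}\otimes\phi^q)$ of classes $\alpha_a\in H^d(K_y,\Lambda)$, where $y\in O_a$.

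(i) If $y\in gL_q\cap L_q$, then $y$ gives an anisotropic vector of $I^\perp/I$, and $e_q$ restricts to zero. Otherwise $y\in O_1$. Each vector of $O_1$ lies in exactly one neighbour, the one along the line spanned by $qy$.

(ii) Up to a normal pro-$q$ subgroup, $K_y$ is $\SO_{2j+1}(\F_q)$ if $a=0$ and $\SO(I^\perp/I)$ if $a\geq1$. A maximal split torus has index prime to $\ell$ in this group. So the cohomology embeds in the Weyl invariants of $\Lambda[x_i]\otimes\bigwedge[dx_i]$, where $\deg x_i=2$ and $\deg dx_i=1$. By Solomon's theorem \cite{Sol}, these invariants are generated by the basic invariant polynomials and their differentials. The elementary symmetric functions of the $x_i^2$ and their differentials are the K\"unneth components of the Chern classes of $L_q/qL_q$, so they extend to $K_q$. The only other generator of degree $\leq2j-1$ is $d(x_1\cdots x_j)$. It occurs when $a\geq1$ and $\chi(q)=1$, and it is the image of $e_q$ under a surjection $\Delta_q\to\Lambda$.

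Thus $\alpha_a$ is the sum of a class restricted from $K_q$ and, if $d=2j-1$ and $\chi(q)=1$, a class $\gamma_a(e_q)$. The first summand contributes zero by Lemma~\ref{l3.1} and the projection formula.

It remains to see that $\gamma_a$ can be chosen independently of $m$ when $\chi(q)=1$. We may take $g$ in a split maximal torus. Any unit is the multiplier of a proper similitude of $L_q$ that centralizes this torus. Such a similitude preserves $e_q$. It also fixes $\alpha$, which is detected on the torus. It therefore transports the classes $\alpha_a$ from one value of $m$ to any other.
\end{proof}

\section{Comparison with the modular curve}
\label{s4}
Fix $x\in V$ with $Q(x)>0$. Put $V'=x^\perp$, $\mathsf{G}'=\SO(V')$ and $\mathsf{K}'=\mathsf{K}\cap\mathsf{G}'(\Af)$. Let $Y'\to Y$ be the corresponding hypersurface, cooriented by $x$. Every $Z(m,\phi)$ is a combination of translates of such classes $[Y']$, formed at conjugate levels. Scaling $Q$ by a positive rational number does not change the objects in Theorem~\ref{t1.1}, apart from finitely many $q$. So we assume $Q(x)=1$.

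The space $V'$ is isotropic because $\dim V'\geq5$. Hence $V'=\Q x'\oplus U$, where $Q(x')=-1$ and $U$ is positive definite of dimension $2j$ and discriminant character $\chi$. We compare $V$ with $M_2(\Q)$ through the coordinates
\begin{align*}
y&=tx+sx'+u,&Q(y)&=t^2-s^2+Q(u),\\
X&=\begin{pmatrix}t+s&b\\c&t-s\end{pmatrix},&\det X&=t^2-s^2-bc.
\end{align*}
For Schwartz functions $\phi$ on $V(\Af)$ and $\varphi$ on $M_2(\Af)$, we write $\phi_t$ and $\varphi_t$ for the functions on $V'(\Af)$ and $\mathfrak{sl}_2(\Af)$ obtained by fixing $t$. Let $D\in\Q_{>0}$ and let $\chi_D$ be the character of $\Q(\sqrt{-D})$.

The function $\phi_t$ defines a special cycle of index $D$ in $Y'$. Its components $M$ are hyperbolic manifolds attached to a space with discriminant character $\chi\chi_D$. We let $\Vol(D,\phi_t)\in\mathcal{K}(\chi\chi_D)$ be the weighted sum of their classes $[M]$.

Suppose that $\varphi$ is rational and bi-invariant under $\mathsf{K}(N)$. Consider the triples $(A,\iota,X^0)$ over $\Qb$ with $(A,\iota)\in\cY$ and $X^0\in\End(A)\otimes\Q$ acting on the Lie algebra by $\epsilon i\sqrt D$, where $\epsilon\in\{+,-\}$. Put
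\[\CM^\epsilon(D,\varphi_t)=\sum_{(A,\iota,X^0)}\varphi_t(\iota^{-1}X^0\iota)\,\tr\big(\Eis_{(A,\iota)}\circ\Sym^kX^0\big)\in K_{2j-1}(\Qb)_\Q .\]
The trace is defined motivically, by restricting $\Eis$ to the $k$-th power of the graph of $X^0$ and pushing forward to the point. Galois acts on $\CM^++\CM^-$ by $\chi$, so this sum vanishes by Theorem~\ref{t2.1}. Hence
\begin{equation}
\label{4.1}
\CM^+=-\CM^-\in\mathcal{K}(\chi\chi_D).
\end{equation}
Let $h_m$ be the Hecke correspondence of the quasi-isogenies $X\colon A_1\to A_2$ of degree $m$, weighted by $\varphi(\iota_2^{-1}X\iota_1)$. It acts on $\mathbb{M}$ by pullback from the second factor, followed by $\Sym^kX^*$ and pushforward to the first factor.

Now fix $\phi$ as in Section~\ref{s3.2} and let $\phi^-$ be its odd part in $t$. Let $\Sigma$ be a finite set of primes such that each $p\notin\Sigma$ is good, $L_p=\Z_px\oplus\Z_px'\oplus(L_p\cap U_p)$, and $\phi$ has the factor $1_{L_p}$. For $q\notin\Sigma$, a superscript $(a)$ means that the factor at $q$ is replaced by the indicator function of $q^{-a}L_q$ or $q^{-a}M_2(\Z_q)$. The goal of this section is the following result.

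\begin{proposition}
\label{p4.1}
There are a level $N$ supported on $\Sigma$ and a rational function $\varphi=\varphi_\Sigma\otimes\bigotimes_{p\notin\Sigma}1_{M_2(\Z_p)}$, odd in $t$, with the following properties.
\begin{enumerate}
\item For all $t\in\Q$, $D\in\Q_{>0}$, $q\notin\Sigma$ and $a\geq0$,
\[\Vol\big(D,\phi^{-,(a)}_t\big)=\chi(q)^aq^{ak}\CM^+\big(D,\varphi_t^{(a)}\big).\]
\item For all $m\in\Q_{>0}$ we have $\int_Y[Y']\cup*Z(m,\phi)\doteq\tr(h_m\mathcal{R})$.
\end{enumerate}
\end{proposition}

\subsection{Local densities}
\label{s4.1}
We use self-dual additive measures, and $d^\times c$ gives volume one to $\widehat\Z^\times$.

\begin{lemma}
\label{l4.2}
There is a constant $C_0\neq0$ with the following property. Every rational Schwartz function $\phi'$ on $V(\Af)$ that is standard outside $\Sigma$ has a rational partner $\varphi$, standard outside $\Sigma$, such that for all $t$ and $s$
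\begin{equation}
\label{4.2}
(-bc)_*\big(\varphi(t,s,b,c)\chi(c)|c|^j\,db\,d^\times c\big)=C_0\,Q_*\big(\phi'(t,s,u)\,du\big)
\end{equation}
as measures on $\Af$. If $\phi'$ is odd in $t$, so is $\varphi$. Moreover, \eqref{4.2} also holds for $\phi'^{(a)}$ and $\chi(q)^aq^{ak}\varphi^{(a)}$.
\end{lemma}

\begin{proof}
The variables $t,s$ are parameters, and we may work at one prime $p$. Let $\psi$ be the standard additive character. For large $|r|$, the integral $\int\phi'(u)\psi(rQ(u))\,du$ is a constant times $\chi(r)|r|^{-j}$ \cite{Weil}. So the right side has a density
\[\delta_1(v)+\chi(v)|v|^{j-1}\delta_2(v)\]
with Schwartz functions $\delta_1,\delta_2$ on $\Q_p$. They can be taken rational after a fixed rescaling of $du$. Up to rational factors, the first term comes from $\varphi=\delta_1(-bc)$ cut off to a small neighbourhood of $c=1$. The second comes from $\delta_2(-bc)$ cut off to a small neighbourhood of $b=-1$. This treats $p\in\Sigma$.

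For $p\notin\Sigma$ the standard function on the left has density $\sum_{i=0}^{\operatorname{ord}v}\chi(p)^ip^{i(1-j)}$. By the classical formula for a unimodular lattice, the density on the right is $1-\chi(p)p^{-j}$ times the same sum. The product of these factors converges since $j\geq2$. Finally, dilating by $q^{-a}$ replaces a density $\delta(v)$ by $\chi(q)^aq^{ak}\delta(q^{2a}v)$ on the left and by $q^{2ak}\delta(q^{2a}v)$ on the right.
\end{proof}

\subsection{The identity in $K$-theory}
\label{s4.2}
Split the Tamagawa measure of $\mathsf{G}'(\A)$ so that its archimedean factor induces the hyperbolic volume, and let $\mu$ be the resulting volume of $\mathsf{K}'$. Write $\overline{\mathsf{B}}$ for the group of matrices $\left(\begin{smallmatrix}y&x\\0&1\end{smallmatrix}\right)$. For functions invariant under the centre, summation over $\Q^\times\backslash\mathsf{B}(\Af)\mathsf{K}(N)/\mathsf{K}(N)$ is integration over $\overline{\mathsf{B}}(\Af)$ against $\nu^{-1}|y|^{-1}dx\,d^\times y$ for some $\nu>0$. Put $C=C_0\mu/\nu$.

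Let $\phi'$ be $\mathsf{K}'$-invariant, let $\varphi$ satisfy \eqref{4.2}, and let $N$ be large enough for $\varphi$. Let $O(D)$ be the product of the local densities at $D$ of $\phi'_t$ on $V'$. The stabilizer in $\mathsf{G}'$ of a vector of norm $D$ has Tamagawa number $2$. The archimedean gauge measure of the quadric $Q=D$ scales as $D^{j-1/2}$. So Siegel's mass formula \cite{Weil} and Proposition~\ref{p2.2} give
\[r_\infty\Vol(D,\phi'_t)\doteq\mu^{-1}D^{j-1/2}O(D).\]

Next let $X_D=\left(\begin{smallmatrix}0&-D\\1&0\end{smallmatrix}\right)$ and $F=\Q[X_D]$. The triples in $\CM^+$ are indexed by $F^\times\backslash\GL_2(\Af)/\mathsf{K}(N)$, and $F^\times$ acts freely. They lie over a fixed point $z_D$ of $X_D$, whose imaginary part has absolute value $\sqrt D$. The endomorphism $\Sym^kX^0$ is $D^{k/2}$ times the one induced by the complex structure. Its projection to the top summand of $\End\cV$ spans the line of type $(0,0)$. So the trace attached to a triple has regulator $\doteq D^{k/2}\mathcal{E}(A,\iota)$, as in \cite{Den}.

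The group $F^\times/\Q^\times$ acts simply transitively on $\mathsf{B}(\Q)\backslash\GL_2(\Q)$, so we may unfold $\mathcal{E}$. Conjugation by $\left(\begin{smallmatrix}c&-s\\0&1\end{smallmatrix}\right)$ takes $X_D$ to the matrix with coordinates $(s,-(D+s^2)/c,c)$. Therefore
\[r_\infty\CM^+(D,\varphi_t)\doteq\nu^{-1}D^{k/2}D^{j/2}\int_{\Af\times\Af^\times}\varphi_t\Big(s,-\frac{D+s^2}{c},c\Big)\chi(c)|c|^{j-1}\,ds\,d^\times c.\]
The integral is the density at $D$ of the pushforward of $\varphi_t\chi(c)|c|^jds\,db\,d^\times c$ by $-s^2-bc$. The local densities are continuous at $D\neq0$, so the local identities in Lemma~\ref{l4.2} show that it equals $C_0O(D)$. Thus
\[r_\infty\CM^+(D,\varphi_t)=C'\,r_\infty\Vol(D,\phi'_t),\qquad C'\doteq C.\]

Both classes lie on the line $\mathcal{K}(\chi\chi_D)$, on which $r_\infty$ is injective. Choose $N$ large enough for a partner of $\phi^-$ and for a partner of the indicator function of a lattice. For the latter function some $\Vol(D,\phi'_0)$ is nonzero, so $C'\in\Q^\times$. We divide the partner of $\phi^-$ by $C'$ and call the result $\varphi$. This proves Proposition~\ref{p4.1}(i). With this normalization \eqref{4.2} holds for $\phi^-$ and $\varphi$ with a new constant $C_0$ that satisfies
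\begin{equation}
\label{4.3}
C_0\nu^{-1}\doteq\mu^{-1}.
\end{equation}

\subsection{The Hodge star}
\label{s4.3}
We now prove Proposition~\ref{p4.1}(ii). Both sides are coefficients of cusp forms, and we compare their Petersson products with an arbitrary cusp form $\Phi$ of weight $j+1$. Let $\mathsf{H}=\SL_2$ with unipotent subgroup $\mathsf{N}$. Write $\omega$ for the Weil representations and $W_\Phi$ for the Whittaker function of $\Phi$.

\paragraph{The hyperbolic side.} The closed form $\theta_\Phi=\int_{[\mathsf{H}]}\overline\Phi\,\theta(\phi)$ is square-integrable by Weil's convergence criterion, since $\dim V-1>3$. It is harmonic because $\omega$ matches the Casimir operators of $\mathsf{G}$ and $\mathsf{H}$. In a cusp with coordinates $(u,r)$, such a form is a constant form in the $du_i$ up to an exponentially small error. So $*\theta_\Phi$ has a primitive of size $O(r^{3-n})$ there. By Stokes' theorem, the $L^2$ pairing of $[Y']$ with $\theta_\Phi$ is the integral over $Y'$ of the normal component of $\theta_\Phi$, up to sign.

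The normal component of the archimedean form is $t$ times a Gaussian, so only $\phi^-$ contributes. Since $\dim V'>4$, the Siegel--Weil formula \cite{Weil} identifies the integral over $Y'$ of the theta series with an absolutely convergent sum
\[\doteq\mu^{-1}\sum_{\gamma\in(\mathsf{B}\cap\mathsf{H})(\Q)\backslash\mathsf{H}(\Q)}\ \sum_{t\in\Q}\omega(\gamma\sigma)(\phi_\infty\otimes\phi^-)(tx),\qquad\sigma\in\mathsf{H}(\A),\]
where $\phi_\infty$ is that normal component. We unfold against $\overline\Phi$. The term $t=0$ vanishes, and the archimedean integral is a positive gamma integral. The Petersson product is therefore
\begin{equation}
\label{4.4}
\doteq\mu^{-1}\int_{\mathsf{N}(\Af)\backslash\mathsf{H}(\Af)}\overline{W_\Phi(\sigma)}\;\omega(\sigma)\phi^-(x)\,d\sigma .
\end{equation}

\paragraph{The modular side.} Let $P(X)\in\CC$ be the complex linear part of $X\in M_2(\R)$, and put $\varphi_\infty(X)=P(X)^{j+1}e^{-\pi\tr(X\,{}^tX)}$. Consider Shimizu's theta kernel for $\varphi_\infty\otimes\varphi$ \cite{Shimizu}. Unfolding it against the Poincar\'e series of index $m$ shows that the $m$-th coefficient of its projection to holomorphic cusp forms is
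\[\doteq m^j\sum_{\det X=m}\varphi(g_2^{-1}Xg_1)\,\overline{P(g_2^{-1}Xg_1)}^{\,-j-1},\]
for representatives $g_1,g_2\in\SL_2(\R)\times\GL_2(\widehat\Z)$. This converges absolutely, and it is $\doteq$ the kernel of $h_m$ on cusp forms \cite{Zag}. In particular,
\begin{equation}
\label{4.5}
\textstyle\sum_mh_me^{2\pi im\tau}\text{ is a cusp form of weight }j+1\text{ on each }\pi^{\mathsf{K}(N)}.
\end{equation}
The product of $\sum_m\tr(h_m\mathcal{R})e^{2\pi im\tau}$ with $\Phi$ is thus $\doteq\int_{\cY(\CC)}\vartheta_\Phi\,\mathcal{E}$. Here, with $\varphi_\sigma=\omega(\sigma)(\varphi_\infty\otimes\varphi)$, the rapidly decreasing function $\vartheta_\Phi$ is
\[\vartheta_\Phi(g)=\int_{[\mathsf{H}]}\overline{\Phi(\sigma)}\sum_{X\in M_2(\Q)}\varphi_\sigma(g^{-1}Xg)\,d\sigma .\]
Let $\widehat\varphi(t,s,b',c)$ be the Fourier transform in $b$. In this model $\mathsf{H}$ acts linearly on $(b',c)$. After Poisson summation, the terms with $(b',c)=0$ form a theta series of the split plane $t^2-s^2$, which is orthogonal to $\Phi$. The other terms form one $\mathsf{H}(\Q)$-orbit, that of $(1,0)$, and we unfold it. Conjugation by $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ multiplies $\widehat\varphi(t,s,1,0)$ by $\psi(-2sx)$, so the constant term of $\vartheta_\Phi$ involves only $s=0$. The term $t=0$ drops out by cuspidality, and the diagonal torus of $\mathsf{H}(\Q)$ moves the others to $t=1$. The constant term at $\operatorname{diag}(y,1)$ is therefore
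\[|y|\int_{\mathsf{N}(\A)\backslash\mathsf{H}(\A)}\overline{W_\Phi(\sigma)}\sum_{b'\in\Q^\times}\widehat{\varphi_\sigma}(1,0,b'y,0)\,d\sigma .\]
Unfolding $\mathcal{E}$ integrates this against $\nu^{-1}\chi(y)|y|^{j-1}d^\times y$. At the real place the integral over $\sigma$ gives the Fourier transform of $\overline{P\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)}^{\,-j-1}$. This is $\doteq y^je^{-4\pi|y|}$ on a half-line and zero on the other, so the archimedean factor is nonzero. The Petersson product is thus
\begin{equation}
\label{4.6}
\doteq\nu^{-1}\int_{\mathsf{N}(\Af)\backslash\mathsf{H}(\Af)}\overline{W_\Phi(\sigma)}\;\mathcal{L}\big(\omega(\sigma)\varphi\big)(1,0)\,d\sigma,
\end{equation}
where $\mathcal{L}(\varphi)(t,s)=\int_{\Af^\times}\widehat\varphi(t,s,y,0)\chi(y)|y|^jd^\times y$.

\paragraph{Comparison.} First let $\sigma$ act only on the variables $u$ and $(b,c)$. Then $\omega(\sigma)\phi^-(t,s,0)$ and $\mathcal{L}(\omega(\sigma)\varphi)(t,s)$ both transform under the Borel subgroup of $\mathsf{H}(\Af)$ by $\chi|\cdot|^j$. At $\sigma=\left(\begin{smallmatrix}0&-1\\1&r\end{smallmatrix}\right)$ they are the Fourier transforms at $r$ of the two measures in \eqref{4.2}, up to a Weil index and a power of $\chi(-1)$. By the product formula these factors depend only on $j$. The big cell is dense, so the second function is $\doteq C_0$ times the first. The action of $\sigma$ on $(t,s)$ is the same on both sides. Hence
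\[\mathcal{L}\big(\omega(\sigma)\varphi\big)(1,0)\doteq C_0\,\omega(\sigma)\phi^-(x)\]
for the full Weil representations. By \eqref{4.3}, the expressions \eqref{4.4} and \eqref{4.6} agree up to a constant depending only on $j$. This completes the proof of Proposition~\ref{p4.1}.\hfill$\square$

\section{Determination of the derived special cycles}
\label{s5}
We keep the notation of Proposition~\ref{p4.1} and fix $m\in\Q_{>0}$. In this section $\ell$ and $q$ are distinct primes outside a finite set that depends on these data, and $a\geq1$ is arbitrary. Let $\mathcal{T}$ be the set of $t\in\Q$ with $t^2<m$ and $\operatorname{ord}_qt=-a$. For $t\in\mathcal{T}$ put $D=m-t^2$. Then $q$ splits in $\Q(\sqrt{-D})$, and the numbers $t+i\sqrt D$ and $t-i\sqrt D$ have valuations $a$ and $-a$ at $\mathfrak q$ in some order. Define the sign $\sg(t)$ by
\[\operatorname{ord}_{\mathfrak q}\big(t+\sg(t)i\sqrt D\big)=a.\]
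It is an odd function of $t$.

\begin{lemma}
\label{l5.1}
We have
\[\int_Y[Y']\cup Z_{q,a}(m,\phi)=\pm\sum_{t\in\mathcal{T}}\sg(t)\red\Vol\big(m-t^2,\phi_t^{-,(a)}\big).\]
\end{lemma}

\begin{proof}
A multiple of $x$ of norm $m$ lies in $L_q$ and hence not in $O_a$. So the two hypersurfaces are transverse, and the left side is the integral of $e_q$ over their fibre product. A component $M$ of the fibre product belongs to a vector $y=tx+y'$ with $y'\in V'$ and $Q(y')=D=m-t^2>0$. It is a hyperbolic manifold for $W=\langle x,y'\rangle^\perp$, and the ordered pair $(x,y')$ orients $W$ and $M$. Let $I$ be the line spanned by $q^ay$ modulo $q$, in the self-dual lattice attached to $M$.

If $\operatorname{ord}_qt>-a$, then the monodromy of $M$ fixes the anisotropic vector $x$ of $I^\perp/I$, and $e_q$ vanishes on $M^*$. If $\operatorname{ord}_qt=-a$, then the weight of $M$ is given by $\phi_t^{(a)}$, and $x$ and $q^ay$ span a self-dual plane. So $W$ has a self-dual lattice with $\overline W\cong I^\perp/I$. The two isotropic lines of the plane are spanned by $x+iy'/\sqrt D$ and $x-iy'/\sqrt D$, and they orient it in opposite ways. The line $I$ is spanned by $x+y'/t\equiv x+\sg(t)iy'/\sqrt D$. Hence $e_q$ equals $\sg(t)e(\overline W)$ up to a fixed sign. Now apply Proposition~\ref{p2.2}. We may replace $\phi$ by $\phi^-$ because $\sg$ is odd.
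\end{proof}

\begin{lemma}
\label{l5.2}
We have
\[\tr(\kappa|_\F\circ h_m\Psi_q^a)=\pm q^{ak}\sum_{t\in\mathcal{T}}\sg(t)\red\CM^+\big(m-t^2,\varphi_t^{(a)}\big).\]
\end{lemma}

\begin{proof}
The operator $h_m\Psi_q^a$ comes from the following correspondence on $\cY_\F$. It classifies the quasi-isogenies $X\colon A_1\to A_2$ of degree $m$ such that $q^aX$ is an isogeny of $q$-divisible groups whose kernel is that of the $q^{2a}$-Frobenius. The weight is $\varphi^q(\iota_2^{-1}X\iota_1)$, and the map on $\cV$ is induced by $q^aX$. The first projection is \'etale, of degree independent of $q$. The second factors through the $q^{2a}$-Frobenius. So Proposition~\ref{pA.1} applies for large $q$. It expresses the left side as a weighted sum over triples $(A,\iota,X)$ with $X\in\End(A)\otimes\Q$.

Write $X=t+X^0$ with $X^0$ of trace zero. The terms of $\Sym^k(t+X^0)$ of degree less than $k$ in $X^0$ lie in the smaller summands of $\End\cV$. The local term is therefore $q^{ak}\tr(\Eis_{(A,\iota)}\circ\Sym^kX^0)$.

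If $A$ is supersingular, every $X$ of degree $m$ satisfies the condition at $q$. So $t+X^0\mapsto-t+X^0$ is an involution of the supersingular part of the fixed scheme. It preserves the local terms and changes the sign of the weight, since $\varphi$ is odd in $t$. This part contributes zero.

If $A$ is ordinary, the condition says that $X$ has valuation $a$ on the connected part of $A[q^\infty]$ and $-a$ on the \'etale part. Equivalently, $t\in\mathcal{T}$, the element $q^aX^0$ is integral at $q$, and it acts on the Lie algebra by $\sg(t)q^ai\sqrt D$ modulo $\mathfrak q$. By the Serre--Tate theorem such a triple $(A,\iota,X^0)$ lifts uniquely to characteristic zero. Conversely, a CM triple with this integrality has good ordinary reduction. The triples with a given $t$ thus form a finite \'etale scheme over the local ring of $F_\chi(\sqrt{-D})$ at $\mathfrak q$, and its generic fibre indexes $\CM^{\sg(t)}(D,\varphi_t^{(a)})$. Corestriction commutes with specialization. The lemma now follows from \eqref{4.1}.
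\end{proof}

The two lemmas and Proposition~\ref{p4.1}(i) give the following formula.

\begin{proposition}
\label{p5.3}
For all $a\geq1$,
\[\int_Y[Y']\cup Z_{q,a}(m,\phi)=\pm\chi(q)^a\tr(\kappa|_\F\circ h_m\Psi_q^a).\]
\end{proposition}

\section{Structure theorems for the derived Hecke action}
\label{s6}
Multiplication by $\eta$ commutes with the Hodge star, and it commutes with $h_{g,\alpha}$ up to the factor $\eta(g)$. For $\Td$ this factor is $\eta(q)$. Pullback to a deeper level commutes with all our operators away from that level and is injective for large $\ell$. We may therefore assume $\eta=1$ in both theorems. We write $H^1_f=H^1(Y,\Qb)_{f,1}$.

\subsection{Proof of Theorem~\ref{t1.1}}
\label{s6.1}
Let $\beta=Z(m_0,\phi)_f$, and let $Y'$ and $\varphi$ be as in Section~\ref{s4}. Choose a multiple $N'$ of $N$ such that $\Theta(\phi)$ and the forms \eqref{4.5} have level $\Gamma(N')$. For a prime $p\equiv1\pmod{N'}$ outside $\Sigma$, the correspondences $h_m$ satisfy
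\[h_{pm}+p^jh_{m/p}=T(p)h_m,\]
where $T(p)$ is the classical Hecke operator. By \eqref{3.1}, the form \eqref{4.5} attached to $\pi$ lies in the twist class of $\pi$. On $\mathbb{M}_{\mathrm{Eis}}$ the same recursion holds with eigenvalue $1+p^j$, whereas $T(p)-1-p^j$ is invertible on cusp forms.

Hence there is a finite algebraic combination $\sum_mw_ma_m$ of Fourier coefficients with two properties. On cusp forms of level $\Gamma(N')$ it computes the $m_0$-th coefficient of the $f$-component, and it vanishes on all sequences that satisfy the recursion with eigenvalue $1+p^j$. Then $\beta=\sum_mw_mZ(m,\phi)$, and $h=\sum_mw_mh_m$ satisfies the hypothesis of Corollary~\ref{c2.4}. Propositions~\ref{p4.1}(ii) and~\ref{p5.3} now give
\begin{align}
\label{6.1}
\int_Y[Y']\cup*\beta&=c_n\,B\reg_\infty(\kappa_f),\\
\label{6.2}
\int_Y[Y']\cup\sum_mw_mZ_{q,a}(m,\phi)&=\pm B\reg_{q,a}(\kappa_f),
\end{align}
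with the same algebraic number $B=B(h)$ and with $c_n\neq0$ depending only on $n$.

Finitely many classes $\beta$ span $H^1_f$, and $H^1_f$ lies in the span of finitely many translates of classes $[Y']$. The $L^2$ pairing is nondegenerate and the summands of \eqref{1.1} are orthogonal for it. So \eqref{6.1} shows that $\reg_\infty(\kappa_f)\neq0$ and that
\[\star_f=\big(c_n\reg_\infty(\kappa_f)\big)^{-1}*\]
is an injective map $H^1_f\to H^{n-1}_c(Y,\Qb)$. It is defined over a number field $E$. This proves (i).

Choose $S$ so that the finitely many relations above hold integrally for $\ell,q\notin S$. We also require that the classes $\beta$ span $H^1(Y,\cO_\lambda)_{f,1}$, and that Hecke operators at primes in $S$ separate the summands of \eqref{1.1} modulo $\lambda$. These operators commute with $\Td$. So $\Td\beta$, like $\star_f\beta$, pairs to zero with the other summands. By Proposition~\ref{p3.2}(i) and \eqref{6.2}, the classes $\Td\beta$ and $\reg_q(\kappa_f)\star_f\beta$ have the same pairing with each $[Y']$, up to a fixed sign that we absorb in $c_n$. Poincar\'e duality gives (ii).\hfill$\square$

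\subsection{Proof of Theorem~\ref{t1.2}}
\label{s6.2}
Take $\ell$ larger than every prime excluded so far. Then no prime $q\equiv1\pmod\ell$ is excluded. Ordinary Hecke operators commute with the Hodge star and so act on $\mathcal{H}$ by scalars. Let $h'=h_{g,\alpha}$ be an operator modulo $\ell^r$ of degree $d>0$ at a prime $q\equiv1\pmod{\ell^r}$.

On $IH^n(Y)$ the eigenvalues of $T_p$ have absolute value $\deg T_p$. By Lemma~\ref{l3.1}, for large $\ell$ the operator $h'$ has no component from $\mathcal{H}$ to degree $n$. It therefore kills $\star_fH^1_f$, and it kills $H^1_f$ if $d>n-2$. If $d<n-2$, it kills $H^1_f$ by Proposition~\ref{p3.2}(ii). If $d=n-2$, the same proposition, \eqref{6.2} and the argument of Section~\ref{s6.1} give
\[h'=\pm\sum_a\gamma_a\big(\reg_{q,a}(\kappa_f)\big)\,\star_f .\]
Taking products and limits proves (i), and also (ii) when $\kappa_{f,\lambda}=0$. Part (iii) follows from Lemma~\ref{l2.3}, since $\reg_\infty(\kappa_f)\neq0$.

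Now suppose that $\kappa_{f,\lambda}\neq0$, and represent it by a cocycle $\varkappa$. Let $\rho$ be the Galois representation of $f$. Let $G_1$ be the absolute Galois group of $F_\chi(\mu_{\ell^\infty})$ and $G_2=G_1\cap\ker\rho$. The Lie algebra of $G_\Q/G_2$ is reductive, and it has no invariants in $\Ad\rho\otimes\chi(j)$ because this representation has nonzero weight. So its cohomology vanishes, and $\varkappa(G_2)$ spans a nonzero subrepresentation $\mathcal{W}$.

We claim that $\tr(\mathcal{W}\rho(\sigma)^{-2})\neq0$ for some $\sigma\in G_1$. If $f$ has no complex multiplication, then $\mathcal{W}=\Ad\rho$, and some $\rho(\sigma)^2$ is not scalar \cite{Ribet}. In the CM case $\mathcal{W}$ contains the line $\xi$ by Lemma~\ref{l2.3}. The ratio of the two characters of $\rho|_{F_\xi}$ is anticyclotomic of infinite order, so it has infinite order on $G_1\cap G_{F_\xi}$. The claim follows in both cases.

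After multiplying $\sigma$ by an element of $G_2$, we may assume that
\[c=2\det\rho(\sigma)\,\tr\big(\varkappa(\sigma)\rho(\sigma)^{-2}\big)\neq0 .\]
By Chebotarev's theorem, for each $r$ there is a place $\mathfrak q$ whose arithmetic Frobenius is so close to $\sigma$ that $q\equiv1\pmod{\ell^r}$ and $\reg_q(\kappa_f)$ maps to $c$ under a surjection $\Delta_q\to\Z/\ell^r$. By Theorem~\ref{t1.1}(ii), the resulting operator acts on $\mathcal{H}$ as $c\star_f$ modulo $\ell^r$. By compactness a subsequence of these operators converges to an element of $\mathbb{T}'_\ell$, which acts as $c\star_f$. So the image of $\mathbb{T}'_\ell$ spans $E_\lambda[\star_f]$. The module $\mathcal{H}\otimes E_\lambda$ is free over this algebra because $\star_f$ is injective on $H^1_f$.\hfill$\square$

\appendix
\section{A Lefschetz formula for extension classes}
\label{sA}
Let $\cY$ be a smooth affine curve over $\F$ with compactification $\overline\cY$. Let $\cV$ be a tamely ramified lisse sheaf of free $\Z_\ell$-modules on $\cY$ whose geometric compactly supported cohomology is a free module $\mathbb{M}$ in degree one. A class $\Eis\in H^1(\cY,\End\cV(j))$ defines $\kappa\in H^1(\F,\End\mathbb{M}(j))$ by cup product. Let $c_1,c_2\colon\mathcal{C}\to\cY$ be finite maps of smooth curves over $\F$. A map $u\colon c_2^*\cV\to c_1^*\cV$ defines the endomorphism $u_{\mathbb{M}}=c_{1*}uc_2^*$ of $\mathbb{M}$.

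\begin{proposition}
\label{pA.1}
Suppose that $c_1$ is \'etale, that $dc_2=0$, and that at each cusp of $\mathcal{C}$ the ramification index of $c_2$ exceeds that of $c_1$. Then the fixed scheme is finite \'etale over $\F$, and in $H^1(\F,\Z_\ell(j))$ we have
\[\tr(\kappa\circ u_{\mathbb{M}})=\pm\sum_{z}\operatorname{cor}_{\F(z)/\F}\tr(\Eis_z\circ u_z),\]
where $z$ runs over its closed points.
\end{proposition}

\begin{proof}
The correspondence is transverse to the diagonal, which gives the first assertion. To remove the cusps we use a blow-up, as Pink \cite{Pink} and Kato--Saito \cite{KS} do for ordinary traces. Blow up $\overline\cY\times\overline\cY$ at the diagonal points $(e,e)$ with $e$ a cusp. Let $\Omega$ be the complement of the strict transform $\mathcal{D}$ of $\overline\cY\times\{\text{cusps}\}$, and let $\varpi\colon\Omega\to\overline\cY\times\overline\cY$ be the projection. Let $\mathcal{F}$ be the extension by zero of $\cV\boxtimes\cV^\vee(1)$ from $\cY\times\cY$ to $\Omega$.

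By the hypothesis on ramification, every cusp of $\mathcal{C}$ maps into $\mathcal{D}$. So $\mathcal{C}\to\Omega$ is proper, and $u$ has a cycle class $[u]\in H^2(\Omega,\mathcal{F})$. The strict transform of the diagonal is a copy of $\overline\cY$ inside $\Omega$. By transversality, the restriction of $[u]$ to it is
\[\textstyle\sum_zz_*(u_z)\in H^2_c(\cY,\End\cV(1)).\]
On the other hand, $[u]$ restricts on the open set $\overline\cY\times\cY$ to the element $u_{\mathbb{M}}$ of $H^0(\F,\mathbb{M}\otimes\mathbb{M}^\vee)$, up to sign. The cup product
\[R\Gamma_c(\cV)\otimes R\Gamma(\cV^\vee(1))\to R\Gamma_c(\End\cV(1))\]
sends this restriction to a second class in $H^2_c(\cY,\End\cV(1))$.

We claim that the two classes agree. Each is induced by a map from the restriction of $R\varpi_*\mathcal{F}$ to the diagonal into the extension by zero of $\End\cV(1)$, and both maps are the identity over $\cY$. So it suffices to show that $R\varpi_*\mathcal{F}$ has zero stalk at $(e,e)$. By proper base change, this stalk is the cohomology of the exceptional curve with coefficients in the derived direct image of $\mathcal{F}$ on the blow-up. That complex vanishes on the exceptional curve away from $\mathcal{D}$ by the definition of $\mathcal{F}$. It also vanishes at the point on $\mathcal{D}$, because for a tame sheaf extension by zero along one branch of a normal crossing commutes with derived direct image along the other. This proves the claim.

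Now take the cup product with $\Eis$, the trace on $\End\cV$, and the pushforward $H^3_c(\cY,\Z_\ell(j+1))\to H^1(\F,\Z_\ell(j))$. The first class gives the sum over the fixed points, by the projection formula. The second gives $\tr(\kappa\circ u_{\mathbb{M}})$ up to sign, by associativity of the cup product and Poincar\'e duality.
\end{proof}

\end{document}
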